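\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Ga}{{\mathbb G}_a}
\newcommand{\OOO}{{\mathcal O}}
\newcommand{\AAA}{{\mathcal A}}
\newcommand{\EEE}{{\mathcal E}}
\newcommand{\XXX}{{\mathcal X}}
\newcommand{\ttt}{{\mathfrak t}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\cha}{\operatorname{char}}

\title[Del Pezzo surfaces of degree one]{Dominant maps between del Pezzo surfaces of degree one and unirationality over PAC fields}
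\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is an old question whether a del Pezzo surface of degree one is unirational over its ground field. We study it over a perfect pseudo algebraically closed field of characteristic different from 2 and 3. We prove that any two such surfaces with the same Galois action on the Picard lattice dominate each other, so that the answer depends only on this action. In positive characteristic we deduce that the answer is always affirmative. The dominant maps are compositions of Abel--Jacobi maps of Halphen surfaces, which act on periods by isogenies.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

By the work of Segre, Manin \cite{Man} and Koll\'ar \cite{Ko-2}, a del Pezzo surface of degree at least 3 over a field $k$ is $k$-unirational as soon as it has a $k$-point. The same holds in degree 2 if the point is sufficiently general \cite{STV}. A del Pezzo surface $S$ of degree 1 always has a $k$-point, the base point of $|-K_S|$, but it is not known whether $S$ is always unirational. Throughout the paper, all fields have characteristic different from 2 and 3.

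Koll\'ar and Mella \cite{KM} proved unirationality when the Picard rank of $S$ over $k$ is at least 2. The first unirational examples of Picard rank 1 were found by Cheltsov, Loginov, Orlov and Prokhorov \cite{CLOP}, who also settled the case $k=\RR$. Their surfaces come from Jacobians of anticanonical pencils on del Pezzo surfaces of higher degree. As they point out, this restricts the action of $\Gal(\bar k/k)$ on the lattice $K_S^\perp\simeq E_8(-1)$. We call this action the \emph{type} of $S$.

A field is \emph{pseudo algebraically closed} (PAC) if every geometrically integral variety over it has a rational point. Infinite algebraic extensions and infinite ultraproducts of finite fields are PAC, and every finite group is a Galois group over some perfect PAC field of any prescribed characteristic \cite{FJ}. Over a PAC field $S$ has a dense set of rational points and, by \cite{Ko-1}, many rational curves. Thus only the geometric part of the problem remains, which is to find a family of rational curves with a rational base.

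We prove that \emph{over a perfect PAC field, any two del Pezzo surfaces of degree 1 of the same type admit dominant separable rational maps onto each other} (Theorem \ref{main}). This includes characteristic zero, and there is no condition on the eight moduli of either surface. We deduce that \emph{over a perfect PAC field of characteristic $p\geq5$, every del Pezzo surface of degree 1 is unirational}, and then so is every geometrically rational surface (Corollary \ref{unirational}). In characteristic zero we do not prove unirationality; we only reduce it to finding one example of each type. The problem over an arbitrary field remains open.

The construction is as follows. Blowing up a point of order 2 on an anticanonical curve of $S$ gives a Halphen surface. Its genus one fibration is a torsor under the Jacobian fibration, and the latter comes from a new del Pezzo surface $S^\flat$, which has the same type as $S$ and is dominated by $S$. As the point moves, so does $S^\flat$. We show that any two surfaces are joined by a chain of such steps, and that the variety of sufficiently long chains has a canonical irreducible component. This component has a point over a PAC field. In characteristic $p$ we can therefore replace $S$ by a surface with a cuspidal anticanonical curve. Such a surface is dominated by a family of Halphen surfaces of index $p$ with a rational base, and the images of their exceptional curves sweep it out.

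The use of Abel--Jacobi maps to dominate a Jacobian fibration goes back at least to Dolgachev--Gross \cite{DG}, and is the basis of \cite{CLOP}. Bogomolov and Tschinkel \cite{BT} used torsors to produce rational multisections. That the Halphen surfaces with a given Jacobian depend on one parameter, and that the multiple fiber changes by an isogeny, is classical; see \cite{CD}, \cite{DLPU}. The sweeping argument in Proposition \ref{cusp} is adapted from Zou's proof \cite{Z} that supersingular K3 surfaces of Artin invariant at most 9 are unirational. The new ingredient is the study of chains.

Section 1 recalls markings and periods. In Section 2 we compute the period of the Jacobian of a Halphen surface. Section 3 treats chains of Halphen surfaces of index 2. Section 4 contains the main results, and ends with a version of Theorem \ref{main} for finite and $p$-adic fields (Proposition \ref{local}).

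\section{Preliminaries}

We denote by $\Omega$ an algebraically closed field. From now on, a \emph{del Pezzo surface} is a smooth del Pezzo surface of degree 1, unless another degree is specified. For the facts recalled in this section, see \cite{De}, \cite{DO}, \cite{SS}.

A del Pezzo surface $S$ over $\Omega$ is a sextic $y^2=x^3+ax+b$ in $\PP(1,1,2,3)$. All the members of $|-K_S|$ are integral curves of arithmetic genus 1, and we take the base point $o$ as their origin. Blowing up $o$ gives a rational elliptic surface, and restriction to the generic fiber identifies $K_S^\perp\subset\Pic S$ with its Mordell--Weil group. Every rational elliptic surface with a section and with irreducible fibers arises in this way. The curve $y=0$ is smooth and connected of genus 4. It meets each smooth member of $|-K_S|$ in the points of order 2.

Let $\ZZ^{1,8}$ have the orthogonal basis $e_0,\dots,e_8$ with $e_0^2=1$ and $e_i^2=-1$ for $i>0$. Put $\kappa=-3e_0+e_1+\dots+e_8$ and $\Lambda=\kappa^\perp$, so that $\ZZ^{1,8}=\ZZ\kappa\oplus\Lambda$. The \emph{roots} are the vectors of square $-2$ in $\Lambda$, and $W=O(\Lambda)$ is the Weyl group of $E_8$. A \emph{marking} of $S$ is an isometry $\Lambda\to K_S^\perp$. It presents $S$ as the blowup of eight ordered points $p_1,\dots,p_8\in\PP^2$ in general position. Marked surfaces have no nontrivial automorphisms. Fixing $p_1,\dots,p_4$, we obtain their fine moduli space as an open subset
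$$
M\subset(\PP^2)^4,
$$
defined over $\ZZ[1/6]$. The group $W$ acts on $M$ by changing the marking.

The \emph{period} of a marked surface $S$ at a curve $E\in|-K_S|$ is the restriction map $\chi:\Lambda\to\Pic^0E$. We call a homomorphism from $\Lambda$ to an abelian group \emph{regular} if its kernel contains no root. The following fact is classical.

\begin{proposition}\label{periods}
Periods are regular. Conversely, let $A$ be an elliptic curve or $\Ga$, and let $\chi:\Lambda\to A(\Omega)$ be regular. Then, up to isomorphism, there is a unique marked del Pezzo surface $S(A,\chi)$ with an anticanonical curve whose period is isomorphic to $(A,\chi)$.
\end{proposition}

\begin{proof}
If $\chi(\alpha)=0$ for a root $\alpha$, then the $(-1)$-curve of class $\alpha-K_S$ passes through $o$. Having degree 1, it is then a component of a member of $|-K_S|$, which is impossible.

Conversely, let $(E,o)$ be the pointed smooth or cuspidal curve of arithmetic genus 1 with $\Pic^0E=A$. Extend $\chi$ to $\ZZ^{1,8}\to\Pic E$ by $-\kappa\mapsto\OOO_E(o)$. Embed $E$ in $\PP^2$ by $\chi(e_0)$, and blow up the points $p_i$ defined by $\chi(e_i)=\OOO_E(p_i)$. They are distinct, because $e_i-e_j$ is a root. A $(-2)$-curve on the blowup would be disjoint from $E$ and would give a root in $\ker\chi$. So the blowup is a del Pezzo surface. Every marked pair is recovered from its period by this construction.
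\end{proof}

The construction works in families. For a fixed elliptic curve $A$, we note that
\begin{equation}\label{dominant}
\Hom(\Lambda,A)\dashrightarrow M,\quad \chi\mapsto S(A,\chi),\quad\text{is dominant.}
\end{equation}
Indeed, on a general $S$ all the singular anticanonical curves are nodal, so the smooth ones have every possible $j$-invariant.

Now let $k$ be a perfect field and $\rho:\Gal(\bar k/k)\to W$ a continuous homomorphism. A del Pezzo surface over $k$ has \emph{type $\rho$} if it has a marking over $\bar k$ which identifies the Galois action on $K_S^\perp$ with $\rho$. Let $M_\rho$ be the twist of $M$ by $\rho$. Since marked surfaces have no nontrivial automorphisms, Galois descent identifies $M_\rho(k)$ with the set of isomorphism classes of del Pezzo surfaces over $k$ endowed with such a marking.

We will use the following description of N\'eron models.

\begin{theorem}[Raynaud]\label{raynaud}
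Let $R$ be a complete discrete valuation ring with residue field $\Omega$. Let $\XXX$ be a regular proper flat curve over $R$ with smooth generic fiber and irreducible special fiber $\XXX_0$, and assume that $H^0(\XXX_0,\OOO)=\Omega$. Then $P=\Pic^0_{\XXX/R}$ is a smooth algebraic space, the closure $H\subset P$ of the unit of the generic fiber is \'etale over $R$, and $P/H$ is the N\'eron model of the generic fiber of $P$.
\end{theorem}

\begin{proof}
See \cite{Ra}, 5.2 and 8.1.4, and \cite{BLR}, Section 9.5.
\end{proof}

\section{Halphen surfaces and their Jacobians}

Let $S=S(A,\chi)$, with anticanonical curve $E$. Let $\xi\in A(\Omega)$ have prime order $m$, and assume that
$$
\bar\chi:\Lambda\longrightarrow A/\langle\xi\rangle
$$
is still regular. We allow $A=\Ga$, in which case $m=\cha\Omega$. Let $q$ be the smooth point of $E$ with $\OOO_E(o-q)=\xi$. Denote by $X$ the blowup of $S$ at $q$, by $D$ the exceptional curve, and by $F$ the proper transform of $E$. Then
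$$
F\in|-K_X|,\qquad \OOO_F(F)=\xi,\qquad K_X^\perp=\Lambda\oplus\ZZ F .
$$

\begin{proposition}\label{halphen}
The following assertions hold:

(i) The system $|mF|$ defines a relatively minimal fibration $f:X\to\PP^1$ whose generic fiber $X_\eta$ is smooth of genus 1. All the fibers other than $mF$ are integral.

(ii) The relatively minimal Jacobian fibration $J$ of $f$ is the blowup of a del Pezzo surface $S^\flat$ at its base point. Restriction to the generic fibers gives an isometry $K_S^\perp\to K_{S^\flat}^\perp$, and for the resulting marking
$$
S^\flat=S(A/\langle\xi\rangle,\bar\chi).
$$

(iii) The map $X_\eta\to J_\eta$, $x\mapsto\OOO(mx-D_\eta)$, defines a dominant rational map $\psi:S\dashrightarrow S^\flat$ of degree $m^2$, separable if $m\neq\cha\Omega$. If $(S,q)$ is defined over a perfect field $k$, then so are $S^\flat$ and $\psi$, and the isometry in (ii) is Galois equivariant.
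\end{proposition}

\begin{proof}
(i) For $0<i<m$, the sheaves $\xi^{\pm i}$ have no cohomology. Hence $h^0(\OOO_X(iF))=1$ and $h^1(\OOO_X(iF))=0$ for $0\leq i<m$, and $|mF|$ is a pencil without base points. For the same reason,
\begin{equation}\label{thick}
H^0(\OOO_{mF})=\Omega,\qquad \Pic^0(mF)=\Pic^0F=A .
\end{equation}
So $f$ has connected fibers of arithmetic genus 1. It is relatively minimal since $K_X=-F$, and generically smooth since $\cha\Omega\neq2,3$. A component of a reducible fiber would be a $(-2)$-curve disjoint from $F$. Its class would be $\alpha+iF$ for a root $\alpha$, and then $\chi(\alpha)+i\xi=0$, contrary to the hypothesis. The support of a second multiple fiber would belong to $|iF|$ with $0<i<m$, which is also impossible.

(ii) Let $N$ be the N\'eron model of $J_\eta$ over $\PP^1$. Theorem \ref{raynaud} applies at every point of $\PP^1$ and gives $\operatorname{Lie}N=R^1f_*\OOO_X$. This line bundle has degree $-\chi(\OOO_X)=-1$, so $J$ is rational. By Tsen's theorem and (i), the Mordell--Weil group of $J$ is
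$$
\Pic^0(X_\eta)=K_X^\perp/\ZZ F=\Lambda .
$$
Its rank is 8, so all the fibers of $J$ are irreducible. This gives $S^\flat$ and a group isomorphism $K_S^\perp\to K_{S^\flat}^\perp$.

To see that it is an isometry, make a finite base change over which $X_\eta$ becomes isomorphic to $J_\eta$, and pull two corresponding classes back to a common smooth model. The pullbacks agree on the generic fiber and are orthogonal to all vertical curves. Hence they differ numerically by a rational multiple of a fiber, and have the same square.

Finally, apply Theorem \ref{raynaud} at $f(F)$. As $H$ is \'etale, the points of its special fiber extend to sections. These are the classes of vertical divisors, that is, the multiples of $F$. By \eqref{thick}, the special fiber of $N$ is therefore $A/\langle\xi\rangle$, and the section defined by $\lambda\in\Lambda$ specializes to $\bar\chi(\lambda)$. Thus $\bar\chi$ is a period of $S^\flat$.

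(iii) Over the algebraic closure of $\Omega(\PP^1)$, the map is multiplication by $m$ followed by a translation. All the constructions commute with separable extensions of the ground field.
\end{proof}

\section{Chains of Halphen surfaces of index two}

Let $Z$ be the moduli space of triples $(A,\chi,\xi)$, where $A$ is an elliptic curve, $\xi$ has order 2, and $\bar\chi$ is regular. By Proposition \ref{periods}, $Z$ is an open subset of the universal curve $y=0$ over $M$. It is defined over $\ZZ[1/6]$ and has two $W$-equivariant morphisms to $M$:
$$
\pi_1(A,\chi,\xi)=S(A,\chi),\qquad \pi_2(A,\chi,\xi)=S(A/\langle\xi\rangle,\bar\chi).
$$
In this section we work over $\Omega$.

\begin{lemma}\label{fibers}
The morphisms $\pi_1$ and $\pi_2$ are smooth and surjective, and their geometric fibers are irreducible curves.
\end{lemma}

\begin{proof}
The fiber $\pi_1^{-1}(S)$ is obtained from the curve $y=0$ on $S$ by removing its intersections with the singular anticanonical curves and with the $(-1)$-curves. This proves the statement for $\pi_1$.

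Passing to the dual isogeny, we can describe a point of $\pi_2^{-1}(S)$ by the following data: a smooth curve $E\in|-K_S|$, a point $\epsilon\in E$ of order 2, and a lifting of the period $\Lambda\to E$ through the isogeny $E/\langle\epsilon\rangle\to E$ dual to the quotient map. Thus $\pi_2$ is the composite of a torsor under $\Hom(\Lambda,\ZZ/2)$ and the projection to $M$ of an open subset of the universal curve $y=0$. It is smooth and surjective.

It remains to check that the torsor is connected for each $S$. Let $y^2=g(x)$ be the generic anticanonical curve of $S$ over $K=\Omega(\PP^1)$, and let $L=K(\theta)$, $g(\theta)=0$, be the function field of the curve $y=0$. The fiber of the dual isogeny over a nonzero section $P$ is obtained by extracting a square root of $x(P)-\theta$ (\cite{Sil}, X.4.9). The map $P\mapsto x(P)-\theta$ of the classical 2-descent induces an injective homomorphism from the Mordell--Weil group modulo 2 to $L^*/L^{*2}$ (\cite{Ca}, \S\,15). So the square roots attached to a basis of $\Lambda$ generate an extension of $L$ of degree $2^8$.
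\end{proof}

A \emph{chain of length $n$} is a sequence $z_1,\dots,z_n\in Z$ with $\pi_2(z_i)=\pi_1(z_{i+1})$. Let $Z_n$ be the variety of such chains, and let $a_n,b_n:Z_n\to M$ send a chain to its beginning $\pi_1(z_1)$ and to its end $\pi_2(z_n)$. By Lemma \ref{fibers}, these morphisms are smooth with irreducible geometric fibers. For $S\in M(\Omega)$, define the irreducible closed subsets
$$
V_n(S)=\overline{b_n(a_n^{-1}(S))},\qquad U_n(S)=\overline{a_n(b_n^{-1}(S))} .
$$

\begin{proposition}\label{dense}
There is an integer $r$ such that $V_n(S)=U_n(S)=M$ for all $S\in M(\Omega)$ and all $n\geq r$.
\end{proposition}

\begin{proof}
We may assume that $\Omega$ is uncountable. Fix $S$ and write $V_n=V_n(S)$. We have $\pi_1^{-1}(V_n)\subset\pi_2^{-1}(V_{n+1})$. These sets are closed and irreducible, of dimensions $\dim V_n+1$ and $\dim V_{n+1}+1$. So $\dim V_n$ is nondecreasing, and the inclusion is an equality for all large $n$. For such $n$, \emph{every chain of length $l$ which ends in $V_{n+l}$ begins in $V_n$.}

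Take a point of $V_n$. A nonzero section of an elliptic surface vanishes on only finitely many fibers, so we can write this point as $S(A,\chi)$ with $A$ elliptic and $\chi$ injective. Let $\tau\in\Hom(\Lambda,A[2^s])$. Then $2^s(\chi+\tau)=2^s\chi$ is injective. Factoring multiplication by $2^s$ into isogenies of degree 2, we get a chain of length $2s$
$$
\text{from }\ S(A,\chi+\tau)\ \text{ to }\ S(A,2^s\chi).
$$
The case $\tau=0$ shows that its end lies in $V_{n+2s}$. Hence $S(A,\chi+\tau)\in V_n$ for all $s$ and $\tau$. The points $\chi+\tau$ are Zariski dense in $\Hom(\Lambda,A)$, so $V_n=M$ by \eqref{dominant}.

The sets $\{S\mid V_n(S)=M\}$ are constructible and increase with $n$. The preceding argument applies over every algebraically closed extension of $\Omega$, so they cover the scheme $M$. By compactness of the constructible topology, there is an $l$ such that $V_l(S)=M$ for all $S$.

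Now write $U_n=U_n(S)$. The same dimension count shows that, for large $n$, every chain of length $l$ which begins in $U_{n+l}$ ends in $U_n$. Taking any $T\in U_{n+l}$, we obtain $U_n\supset V_l(T)=M$. Uniformity in $S$ follows as before.
\end{proof}

The next lemma will control the Stein factorization of $b_n|_{a_n^{-1}(S)}$. Let $\EEE\to Y$ be the Legendre family of elliptic curves over $\Omega$, and let $A$ be its generic fiber over a separable closure of $\Omega(Y)$. Denote by $\sigma:\Hom(\Lambda,A)\dashrightarrow M$ the map $\chi\mapsto S(A,\chi)$.

\begin{lemma}\label{cover}
Let $L$ be a finite separable extension of $\Omega(M)$. Suppose that the \'etale algebra $\sigma^*L$ is unramified along every prime divisor of the abelian variety $\Hom(\Lambda,A)$. Then $L=\Omega(M)$.
\end{lemma}

\begin{proof}
Let $\AAA\subset\Hom(\Lambda,\EEE)$ be the open set on which the points $p_i$ from the proof of Proposition \ref{periods} are distinct and no three of $p_1,\dots,p_4$ are collinear. The construction gives a morphism $\sigma:\AAA\to(\PP^2)^4$, which we claim is smooth. Since $Y$ is \'etale over the moduli stack of elliptic curves, $\AAA$ is \'etale over the variety of pairs formed by such a configuration and a smooth cubic through it. Eight distinct points of a smooth cubic impose independent conditions on cubics. So this variety is open in a $\PP^1$-bundle over an open subset of $(\PP^2)^4$, and the claim follows.

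Let $B\subset(\PP^2)^4$ be a prime divisor. The configurations with two equal points, four points on a line or seven on a conic form a subset of codimension 2. Any other configuration defines a weak del Pezzo surface and lies on a smooth cubic. Hence $\sigma^{-1}(B)$ is a nonempty divisor. By \eqref{dominant} it contains no fiber of $\AAA\to Y$, so its components dominate $Y$. By hypothesis, $\sigma^*L$ is unramified along them, and since $\sigma$ is smooth, $L$ is unramified along $B$.

By purity of the branch locus, the normalization of $(\PP^2)^4$ in $L$ is \'etale. But $(\PP^2)^4$ is simply connected.
\end{proof}

\begin{proposition}\label{irreducible}
Let $S\in M(\Omega)$. For large $n$, the generic fiber of $b_n:a_n^{-1}(S)\to M$ is geometrically irreducible.
\end{proposition}

\begin{proof}
Put $C_n=a_n^{-1}(S)$. For $n\geq r$, let $L_n$ be the separable algebraic closure of $\Omega(M)$ in $\Omega(C_n)$. Its degree $d_n$ is the number of geometric components of the generic fiber of $C_n\to M$.

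We have $C_{n+1}=C_n\times_{M,\pi_1}Z$, so the separable algebraic closure of $\Omega(Z)$ in $\Omega(C_{n+1})$ is $\pi_1^*L_n=L_n\otimes_{\Omega(M),\pi_1}\Omega(Z)$. By Lemma \ref{fibers}, $\pi_2^*L_{n+1}$ is a field, and therefore embeds in this closure. Hence $d_{n+1}\leq d_n$, and for all large $n$ there is an isomorphism of $\Omega(Z)$-algebras
\begin{equation}\label{compatible}
\pi_1^*L_n\simeq\pi_2^*L_{n+1}.
\end{equation}

Let $A$ be as in Lemma \ref{cover}. Factor multiplication by $2^s$ into isogenies $\varphi_i:A_{i-1}\to A_i$ of degree 2, with $A_0=A_{2s}=A$. The $j$-invariant of $A_{i-1}$ is transcendental over $\Omega$ and $\dim Z=9$, so the map
$$
\Hom(\Lambda,A_{i-1})\dashrightarrow Z,\qquad\chi\mapsto(A_{i-1},\chi,\ker\varphi_i)
$$
sends the generic point to the generic point of $Z$. Pulling back the isomorphisms \eqref{compatible} by these maps, we obtain
$$
\sigma^*L_n\simeq[2^s]^*\sigma^*L_{n+2s}\qquad\text{for every }s .
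$$
Thus the branch divisor of $\sigma^*L_n$ on $\Hom(\Lambda,A)$ is invariant under translation by all points of 2-power order. These points are Zariski dense, so the divisor is empty. Lemma \ref{cover} gives $d_n=1$.
\end{proof}

\section{Unirationality via chains}

\begin{theorem}\label{main}
Let $k$ be a perfect PAC field of characteristic different from 2 and 3. Let $S$ and $S'$ be del Pezzo surfaces of degree 1 over $k$ of the same type $\rho$. Then there is a dominant separable rational map $S'\dashrightarrow S$ over $k$, whose degree is a power of 4.
\end{theorem}

\begin{proof}
Choose markings, so that $S,S'\in M_\rho(k)$. Twist the varieties $Z_n$ by $\rho$, and consider the geometrically irreducible $k$-varieties $C'=a_n^{-1}(S')$ and $C=b_n^{-1}(S)$. Take $n$ large. Then $a_n:C\to M_\rho$ is dominant by Proposition \ref{dense}, and $b_n:C'\to M_\rho$ has a geometrically irreducible generic fiber by Proposition \ref{irreducible}. Hence the variety
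$$
C'\times_{M_\rho}C
$$
of chains of length $2n$ from $S'$ to $S$ has exactly one geometric component $\Gamma$ which dominates $C$. By uniqueness, $\Gamma$ is Galois invariant. As $k$ is perfect, $\Gamma$ with its reduced structure is a geometrically integral $k$-variety, so it has a $k$-point.

This point is a sequence of pairs $(S_i,q_i)$ over $k$, $0\leq i<2n$, with $S_0=S'$; put $S_{2n}=S$. By Proposition \ref{halphen}, $S_i^\flat$ and $S_{i+1}$ define the same point of $M_\rho(k)$, so they are isomorphic over $k$. The composite of the maps $\psi:S_i\dashrightarrow S_{i+1}$ has the required properties.
\end{proof}

We now construct one unirational surface of each type in characteristic $p\geq5$. As in Shioda's construction of surfaces with a given Galois action (see \cite{SS}), we use periods in $\Ga$. Put $\ttt=\Hom(\Lambda,\Ga)$. The map $\wp(z)=z^p-z$ identifies $\Ga/\FF_p$ with $\Ga$ and induces a $W$-equivariant \'etale isogeny $\wp:\ttt\to\ttt$. If $\wp\chi$ is regular, then Proposition \ref{halphen} applies to $(\Ga,\chi)$ with $\xi=1$ and $m=p$. We denote the resulting Halphen surface and its exceptional curve by $X_\chi$ and $D_\chi$. The curve $D_\chi$ has degree $p$ over $\PP^1$, and
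\begin{equation}\label{additive}
S(\Ga,\chi)^\flat=S(\Ga,\wp\chi).
\end{equation}

\begin{lemma}\label{separable}
There is a dense open set $\ttt^\circ\subset\ttt$ such that, for $\chi\in\ttt^\circ(\Omega)$, the homomorphism $\wp\chi$ is regular and the following hold:

(i) The anticanonical pencil of $S(\Ga,\wp\chi)$ has nonconstant $j$-invariant.

(ii) The morphism $D_\chi\to\PP^1$ is separable.
\end{lemma}

\begin{proof}
Both conditions are open on the set where $\wp\chi$ is regular, so it suffices to satisfy each of them once. For (i), take $y^2=x^3+ax+b$ with $b$ a squarefree sextic and $a$ a general quartic vanishing at one root of $b$. This surface is smooth, has a cuspidal anticanonical curve and has nonconstant $j$. By Proposition \ref{periods}, it is of the form $S(\Ga,\wp\chi)$.

For (ii), start with any $X=X_\chi$. It contains nine disjoint $(-1)$-curves, namely $D_\chi$ and the curves over $p_1,\dots,p_8$. Here $q\neq p_i$, because $\kappa+e_i$ is a root. We claim that one of the nine curves is separable over $\PP^1$.

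View $f$ as a rational function with polar divisor $pF$. Then $df\neq0$, and $X$ has no nonzero regular 1-forms, so $df$ has a pole of some order $\nu\geq1$ along $F$. The other fibers are reduced, so the section $df$ of $\Omega^1_X(\nu F)$ has isolated zeros. Its zero scheme has length
$$
c_2(\Omega_X^1(\nu F))=c_2(X)=12 .
$$
If a $(-1)$-curve $D'$ is inseparable over $\PP^1$, then the restriction of this section to $D'$ lies in the twisted conormal bundle $\OOO_{D'}(-D'+\nu F)$, of degree $\nu+1\geq2$. So the zero scheme meets $D'$ in length at least 2. This cannot happen for nine disjoint curves, which proves the claim.

Contract a separable one. Since $X$ has no $(-2)$-curves, we get a del Pezzo surface. Mark it, and let $\chi'$ be its period at the image of $F$, with the same identification $\Pic^0F=\Ga$. Both $\wp\chi$ and $\wp\chi'$ represent the restriction map $K_X^\perp/\ZZ F\to\Ga/\FF_p$, so $\wp\chi'$ is regular. By construction $X_{\chi'}=X$, and $D_{\chi'}$ is the contracted curve.
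\end{proof}

\begin{proposition}\label{cusp}
Let $k$ be an infinite perfect field of characteristic $p\geq5$. For every $\rho:\Gal(\bar k/k)\to W$, there is a $k$-unirational del Pezzo surface of degree 1 of type $\rho$.
\end{proposition}

\begin{proof}
The twist $\ttt_\rho$ is a vector space over $k$ by Hilbert's Theorem 90, and $\wp$ descends to it. As $k$ is infinite and $\wp$ is finite, there is a $\chi_0\in\ttt_\rho(k)$ with $\wp^{-1}(\chi_0)\subset\ttt^\circ$. We will show that the $k$-surface $S=S(\Ga,\chi_0)$, which has type $\rho$, is unirational. Let $J\to\PP^1$ be its elliptic surface.

Let $G\subset\ttt_\rho$ be the identity component of the inverse image under $\wp$ of the line spanned by $\chi_0$. It is a smooth connected unipotent group of dimension 1 over a perfect field, so $G\simeq\Ga$. For $u\in G$, write $\wp u=c(u)\chi_0$. The map $c:G\to\Ga$ is finite and surjective, so $G$ meets $\ttt^\circ$. For $u\in G\cap\ttt^\circ$, multiplication by $c(u)$ is an automorphism of $\Ga$, and \eqref{additive} gives
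$$
S(\Ga,u)^\flat=S(\Ga,c(u)\chi_0)=S .
$$
Thus all the surfaces $X_u$ have the same Jacobian $J$.

Apply Proposition \ref{halphen} (iii) to the generic point of $G$, over the perfect closure $k_1$ of $k(G)$. The restriction of $\psi$ to the exceptional curve is a map $\PP^1_{k_1}\to J_{k_1}$. It is defined over $k(G)^{1/p^e}$ for some $e$, and this is again a rational function field over $k$. We obtain a rational map
$$
\Psi:\mathbb A^1_k\times\PP^1_k\dashrightarrow J .
$$

To prove that $\Psi$ is dominant, we argue as in \cite{Z}. Suppose that it is not. Then there is a horizontal irreducible curve $R\subset J_{\bar k}$ such that $\psi(D_u)=R$ for infinitely many $u\in(G\cap\ttt^\circ)(\bar k)$. The degree of $R$ over $\PP^1$ is 1 or $p$. Put $K=\bar k(\PP^1)$.

If the degree is 1, then the $p$ distinct $K^{\rm sep}$-points of the generic fiber of $D_u$ have the same image under $\psi$. Their differences are points of order $p$ in $J_\eta(K^{\rm sep})$. The dual of the quotient by such a point is a purely inseparable isogeny of degree $p$ onto $J_\eta$. So $j(J_\eta)$ is a $p$-th power in $K^{\rm sep}$, and hence in $K$. But $j(J_\eta)$ is nonconstant, and its poles are simple because the fibers of $J$ are irreducible. This is a contradiction.

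If the degree is $p$, then $D_u\to R$ is birational. All the torsors $(X_u)_\eta$ then have points over the same finite separable extension $\bar k(R)$ of $K$. Let $L$ be its Galois closure. The group $J_\eta(L)$ is finitely generated by the Lang--N\'eron theorem, so $H^1(\Gal(L/K),J_\eta(L))$ is finite. By uniqueness of relatively minimal models, infinitely many of the $X_u$ are isomorphic.

On the other hand, $X_u$ has a unique anticanonical curve $F$, and there is a unique isomorphism $\Pic^0F\simeq\Ga$ taking $\OOO_F(F)$ to 1. Applying $\wp$ to the image of $K_{X_u}^\perp$ in $\Ga$, we recover from $X_u$ the nonzero finite subgroup $c(u)\chi_0(\Lambda)\subset\bar k$. This leaves finitely many possibilities for $c(u)$, hence for $u$, and again we have a contradiction.
\end{proof}

\begin{corollary}\label{unirational}
Let $k$ be a perfect PAC field of characteristic $p\geq5$. Then every del Pezzo surface of degree 1 over $k$ is $k$-unirational. More generally, so is every smooth projective geometrically rational surface over $k$.
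\end{corollary}

\begin{proof}
A PAC field is infinite. By Theorem \ref{main}, a del Pezzo surface of degree 1 is dominated by the unirational surface of the same type given by Proposition \ref{cusp}.

By \cite{Is}, any geometrically rational surface is birational over $k$ to a del Pezzo surface of some degree or to a conic bundle. Its $k$-points are dense, so in the first case we can blow up general $k$-points to reach degree 1. In the second case we use Koll\'ar's theorem \cite{Ko-1}: over a large field, in particular over a PAC field, a smooth projective separably rationally connected variety with a $k$-point admits a $k$-morphism from $\PP^1$ along which the tangent bundle is ample. Such a curve dominates the base of the conic bundle. After base change to it, the conic bundle acquires a section and becomes $k$-rational.
\end{proof}

\begin{remark}
The map $\Psi$ has no analogue in characteristic zero, where $\Ga$ has no torsion. Over a PAC field of characteristic zero, Theorem \ref{main} shows that either all the surfaces of a given type are unirational or none is. We do not know whether the second alternative occurs. The next proposition gives the same dichotomy for $p$-adic surfaces with good reduction, that is, generic fibers of smooth families of del Pezzo surfaces over the ring of integers.
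\end{remark}

\begin{proposition}\label{local}
There is an absolute constant $c_0$ with the following property. Let $S$, $S'$ be del Pezzo surfaces of degree 1 over a field $K$, and assume one of the following:

(i) $K$ is finite, $\cha K\geq5$ and $|K|\geq c_0$;

(ii) $K$ is a finite extension of $\QQ_p$ with $p\geq c_0$, and $S$, $S'$ have good reduction.

If the Frobenius elements of $S$ and $S'$ are conjugate in $W$, then there is a dominant separable rational map $S'\dashrightarrow S$ over $K$.
\end{proposition}

\begin{proof}
Suppose there is a sequence of counterexamples to (i) over fields $k_i$ with $|k_i|\to\infty$. Passing to a subsequence and choosing markings, we can assume that Frobenius always acts by the same $w\in W$, of order $e$. A nonprincipal ultraproduct $k$ of the $k_i$ is perfect and PAC \cite{Ax}. The ultraproduct of their extensions of degree $e$ is a cyclic extension of $k$ with a distinguished generator; let $\rho$ send this generator to $w$. Our surfaces define two points of $M_\rho(k)$. By the proof of Theorem \ref{main}, they are joined over $k$ by a chain of some length $2n$. By \L o\'s's theorem, such a chain exists over infinitely many $k_i$, and Proposition \ref{halphen} gives a contradiction.

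For (ii), take counterexamples with residue characteristics tending to infinity, and apply the same argument to the reductions. Now $\cha k=0$. In the notation of Theorem \ref{main}, $\Gamma$ dominates $C'$, so we can choose the $k$-point of $\Gamma$ above the dense open set on which $b_n:C'\to M_\rho$ is smooth. Since $a_n$ and $b_n$ are smooth, the morphism
$$
(a_{2n},b_{2n}):Z_{2n}\longrightarrow M\times M
$$
is then smooth at the chosen chain. The same holds for the resulting chains over infinitely many of the residue fields. Twist this morphism by $w$ over the ring of integers of the corresponding field $K$. By Hensel's lemma, the chain lifts to a chain from $S'$ to $S$ over $K$, which is again a contradiction.
\end{proof}

\end{document}
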